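\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Abelian Subgroups, Volume and Ricci Curvature]{Optimal Volume Bounds for Abelian Subgroups of Covering Groups under a Lower Ricci Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bru\`e, Naber and Semola showed that fundamental groups of closed $n$-manifolds with positive Ricci curvature need not be uniformly virtually abelian. We bound this failure in terms of volume. A finite group acting freely and isometrically on a closed $n$-manifold with $\Ric\ge -(n-1)$, diameter at most $D$ and volume $v$ has, for every $\delta>0$, an abelian subgroup of index at most $C(n,D,\delta)\,v^{-(n-1)/2-\delta}$. The exponent $(n-1)/2$ is optimal in every odd dimension. As a consequence, the conjecture of Pan and Rong holds up to this power of the volume of the compact factor of the universal cover.
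\end{abstract}

\maketitle

\section{Introduction}

By the generalized Margulis lemma of Kapovitch and Wilking \cite{KW}, the fundamental group of a closed $n$-manifold with $\Ric\ge0$ is nilpotent up to an index which depends only on $n$. They asked whether nilpotent can be replaced by abelian, and Pan and Rong \cite{PR} conjectured that it can. Bru\`e, Naber and Semola \cite{BNS} disproved the conjecture: up to an extension of degree two, all the finite Heisenberg groups $H_3(\Z/k\Z)$ occur in dimension nine.

Such examples must have collapsing universal covers. Indeed, by the work of Mazur, Rong and Wang \cite{MRW} and of Santos-Rodr\'iguez and Zamora \cite{SZ}, the index of an abelian subgroup is bounded once the volume of the universal cover is bounded below. These results rest on compactness and give no rate. They leave open how much collapse is needed to produce a given amount of noncommutativity, which is the question studied here.

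Recall that the universal cover of a closed manifold $M$ with $\Ric\ge0$ splits as $\R^m\times N$ with $N$ compact \cite{CG}. Set $v(M):=\vol(N)/\diam(N)^{\dim N}$, with $v(M):=1$ if $N$ is a point. We write $Z(G)$ for the center of a group $G$.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$ be a closed manifold with $\Ric\ge0$, $n\ge 2$, and let $\delta>0$. Then:
\begin{enumerate}
\item $\pi_1(M)$ has an abelian subgroup of index at most $C(n,\delta)\,v(M)^{-\frac{n-1}{2}-\delta}$;
\item $\pi_1(M)$ has a subgroup $G$ of index at most $C(n)$ with
$[G:Z(G)]\le C(n,\delta)\,v(M)^{-(n-1)-\delta}$.
\end{enumerate}
\end{theorem}

For instance, if $\Ric\ge n-1$ and every abelian subgroup of $\pi_1(M)$ has index at least $k$, then the universal cover has volume at most $C(n,\delta)\,k^{-\frac{2}{n-1}+\delta}$. We deduce Theorem \ref{thm:main} from the following statement about finite normal covers.

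\begin{theorem}\label{thm:cover}
Let $(X^n,g)$ be a closed connected manifold with $n\ge2$, $\Ric\ge-(n-1)$, $\diam(X)\le D$ and $\vol(X)=v$. Let $\Gamma$ be a finite group acting freely and isometrically on $X$. Then $\Gamma$ has a nilpotent subgroup $G$ of index at most $C(n,D)$ such that for every $\delta>0$:
\begin{enumerate}
\item $G$ has an abelian subgroup of index at most $C(n,D,\delta)\,v^{-\frac{n-1}{2}-\delta}$;
\item $[G:Z(G)]\le C(n,D,\delta)\,v^{-(n-1)-\delta}$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:sharp}
The extent to which these results are optimal is as follows.
\begin{itemize}
\item[i)] For odd $n$, neither $(n-1)/2$ nor $n-1$ can be lowered in Theorem \ref{thm:cover}, even under two-sided bounds on the sectional curvature. For even $n$ they cannot be lowered below $(n-2)/2$ and $n-2$. See Section \ref{sec:Heis}.
\item[ii)] The examples in i) are not simply connected. By \cite{BNS} the dependence on $v(M)$ cannot be removed from Theorem \ref{thm:main} when $n\ge9$, but we do not know whether the exponents there are optimal.
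\end{itemize}
\end{remark}

\subsection*{Broader Mathematical Context}
Fukaya and Yamaguchi \cite{FY} conjectured that under $\sec\ge0$ the index of an abelian subgroup is bounded by the dimension alone. We do not settle this conjecture, for which we obtain only the bound of Theorem \ref{thm:main}. It is known in dimension four \cite{BNS4} and under assumptions of torus symmetry \cite{Wi}. For open manifolds with $\Ric>0$ the fundamental group need not be virtually abelian at all \cite{We}.

Our proof borrows several ideas. Moving short loops along almost parallel vector fields is the mechanism behind the zooming in diffeomorphisms of \cite{KW}, and it has a predecessor in the gradient push of \cite{KPT}. We do not follow individual points along flows. Instead we estimate one entropy and add its increments over nested partitions, a device familiar from fractal geometry, see \cite{HS}. This is what turns a qualitative statement at each scale into an exact exponent. The passage from many almost commuting pairs to a large center is in the spirit of Neumann \cite{Ne}.

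\section{Preliminaries}

Unless other dependences are displayed, $C$ and $c$ are positive constants depending only on $n$ and $D$. By Bishop--Gromov, closed manifolds with $\Ric\ge-(n-1)$ and $\diam\le D$ have volume at most $C$ and are doubling at all scales, with doubling constant $C$.

\subsection{Nilpotent Groups and the Margulis Lemma}
We say that a group has \emph{length at most $n$} if it has a central series with at most $n$ factors, all cyclic. This property passes to subgroups and quotients. Such a group is nilpotent of class at most $n$ and is generated by $n$ elements. In a finite group of length at most $n$,
\begin{equation}\label{eq:order}
\#\{\text{elements of order at most }E\}\le E^{n^2+1}\,.
\end{equation}
Indeed, the elements of order $e$ generate a subgroup whose lower central factors have exponent dividing $e$. There are at most $n$ such factors, and each has order at most $e^n$.

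Part (1) below is due to Kapovitch and Wilking \cite[Theorem 1]{KW}. Part (2) is the case $k=n-1$ of the refinement by Naber and Zhang \cite{NZ}, which bounds the length by $n-k$ on balls close to $\R^k$.

\begin{theorem}\label{thm:Margulis}
There are $\eps_0(n)>0$ and $w(n)$ with the following property. Let $Y^n$ be complete with $\Ric\ge-(n-1)$, let $y\in Y$, and let $\Pi$ be the image of $\pi_1(B(y,\eps_0))\to\pi_1(Y)$.
\begin{enumerate}
\item $\Pi$ has a subgroup of index at most $w$ and length at most $n$.
\item If $B(y,2)$ is $\eps_0$-close in the Gromov--Hausdorff sense to $B(0,2)\subset\R^{n-1}$, then $\Pi$ has a cyclic subgroup of index at most $w$.
\end{enumerate}
\end{theorem}

\subsection{Ricci Limits}\label{sec:limits}
We use the following facts about complete $n$-manifolds with $\Ric\ge-(n-1)$.
\begin{itemize}
\item[(R1)] In a pointed limit of such manifolds, for almost every point with respect to a renormalized limit measure there is $k$ such that every tangent cone at the point is $\R^k$ \cite{CC97}.
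\item[(R2)] If $\Ric_{Y_\alpha}\ge-o(1)$ and $(Y_\alpha,y_\alpha)\to(\R^k,0)$, then the renormalized volumes converge to a multiple of Lebesgue measure \cite{CC97}. If $k=n$, the volumes of balls converge to the Euclidean ones \cite{Co}.
\item[(R3)] In the situation of (R2), for each $R$ there are harmonic maps $b:B(y_\alpha,R)\to\R^k$ with uniformly bounded gradient which converge uniformly to the identity, and such that the averages of $|\langle\nabla b_l,\nabla b_{l'}\rangle-\delta_{ll'}|$ and $|\Hess b_l|$ tend to zero \cite{CC96}.
\item[(R4)] The segment inequality \cite{CC96}: for $r\le 3$ and $u\ge0$, with $\gamma_{yz}$ a minimizing geodesic from $y$ to $z$,
\[
\int_{B(x,r)\times B(x,r)}\int_{\gamma_{yz}}u\;\le\; C\,r\vol B(x,r)\int_{B(x,2r)}u\,.
\]
\end{itemize}
We also use equivariant Gromov--Hausdorff convergence, and the fact that quotients converge to the quotient of the limit \cite{FY}.

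\subsection{Cubes}\label{sec:cubes}
Let $Y$ be closed with $\Ric\ge-(n-1)$ and $\diam\le D$. By Christ \cite[Theorem 11]{Ch} there are $\kappa\in(0,1/2)$, $A_0\ge1$ and $\theta>0$, depending only on $n$ and $D$, and nested partitions $\cQ_0,\cQ_1,\dots$ of $Y$, up to null sets, into open sets called cubes. Each $Q\in\cQ_j$ has diameter at most $A_0\kappa^j$, contains a ball of radius $\kappa^j/A_0$, and satisfies
\begin{equation}\label{eq:boundary}
\vol\{x\in Q:\ d(x,Y\setminus Q)\le t\kappa^j\}\le A_0\,t^\theta\vol(Q)\qquad\text{for all }t>0\,.
\end{equation}
Let $Q_j(y)$ be the cube of $\cQ_j$ containing $y$, and put $Q_{-1}(y):=Y$. By doubling,
\begin{equation}\label{eq:child}
\vol Q_{j+1}(y)\ge c\,\vol Q_j(y)\qquad\text{for all }j\ge-1\,.
\end{equation}

\subsection{Heisenberg Nilmanifolds}\label{sec:Heis}
The following actions are well known, see \cite{Za,CPS,BNS}. Let $n=2m+1$ and let $\mathcal H=\R^m\times\R^m\times\R$ with the product
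\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y')\,.
\]
Fix a left invariant metric with $\Ric\ge-(n-1)$. For a prime $q$ consider the lattices
\[
\Lambda_q:=\Z^m\times\Z^m\times q^{-1}\Z\ \triangleleft\ \Lambda_q':=q^{-1}\Z^m\times q^{-1}\Z^m\times q^{-2}\Z\,.
\]
The manifold $X_q:=\Lambda_q\backslash\mathcal H$ is a $q$-fold quotient of the fixed manifold $\Z^n\backslash\mathcal H$. So it has bounded curvature, bounded diameter and volume $c/q$. The group $\Lambda'_q/\Lambda_q$ acts freely and isometrically on $X_q$, and it is the Heisenberg group of order $q^{2m+1}$. Its abelian subgroups have index at least $q^{(n-1)/2}$, its center has index $q^{n-1}$, and it has no proper subgroup of index less than $q$. Together with the products $X_q\times S^1$, this proves Remark \ref{rem:sharp} i).

\section{Structure of the Argument}

Let $X$ and $\Gamma$ be as in Theorem \ref{thm:cover}, and fix $x\in X$. Apply Theorem \ref{thm:Margulis} (1) to $X/\Gamma$ at the image of $x$. The image of $\Pi$ in $\Gamma$ contains every $\gamma$ with $d(x,\gamma x)<\eps_0$. Representatives of its left cosets therefore move $x$ to $\eps_0$-separated points, and its index is at most $C$. Hence $\Gamma$ has a subgroup $G$ of index at most $C$ and length at most $n$. From now on we work with this $G$. We let $\mu:=\vol/v$ and fix cubes on $X$.

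\subsection{Sketch of Proof}
Consider the set of elements of $G$ which move a point $y$ by at most $r$. Replacing $y$ by $by$ conjugates this set by $b$. If the set did not depend on $y$, it would be invariant under conjugation. We show that this is nearly true: the information which the set carries about $y$ is $o(\log(1/r))$. At most scales both $X$ and $X/G$ look Euclidean, and $G$ acts almost by translations. At such a scale there are $G$-invariant, almost parallel vector fields in all visible directions. The set hardly changes along them, so the scale contributes almost no information.

It follows that many short elements have many short conjugates. Suppose that $r$ is a little below the smallest scale at which $X$ is collapsed. Then no nontrivial subgroup has orbits that small, and this forces the short elements to be essentially central. So the index of the center is about the number of $r$-balls needed to cover $X$, which is at most about $v^{-(n-1)}$. At the larger scale where just one direction remains collapsed, the same argument gives a subgroup with a virtually cyclic commutator subgroup. This accounts for the square root in the bound for abelian subgroups.

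\subsection{Short Elements as a Probability Measure}
For $y\in X$ and $a\in G$ put
\[
|a|_y:=d(y,ay)\,,\qquad S_y(t):=\{a\in G:\ |a|_y\le t\}\,.
\]
Note that $S_{y'}(t)\subset S_y(t+2d(y,y'))$. For $\lambda\ge1$ and $t>0$ we have
\begin{equation}\label{eq:count}
|S_y(\lambda t)|\le C(n,D,\lambda)\,|S_y(t)|\,,\qquad |S_y(t)|\ge c\,|G|\,\mu(B(y,t))\,.
\end{equation}
For the first inequality, cover the closed ball of radius $\lambda t$ about $y$ by boundedly many balls of radius $t/2$. Each of them contains at most $|S_y(t)|$ points of the orbit of $y$. For the second, a point of $X$ lies in at most $|S_y(t)|$ of the balls $B(ay,t/2)$.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$ and $|\chi'|\le2$. Given $0<r\le1$, define
\begin{gather*}
\omega(y,z):=\chi\big(d(y,z)/r\big)\,,\qquad f_a(y):=\int_X\omega(y,z)\,\omega(z,ay)\,dz\,,\\
f:=\sum_{a\in G}f_a\,,\qquad p_a:=f_a/f\,.
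\end{gather*}
The functions $p_a$ are Lipschitz, and $p(y):=(p_a(y))_{a\in G}$ is a probability measure on $G$ supported in $S_y(4r)$. We have $f_a(y)\le\vol B(y,2r)$ for all $a$, and $f_a(y)\ge\vol B(y,r/2)$ for $a\in S_y(r/2)$. So by \eqref{eq:count},
\begin{equation}\label{eq:f}
f(y)\ge c\,|S_y(r)|\vol B(y,r)\,,\qquad p_a(y)\le C/|S_y(r)|\,.
\end{equation}
Let $p_Q$ denote the average of $p$ over a set $Q$. Since $p_{bab^{-1}}(by)=p_a(y)$, the measure $p_X$ is invariant under conjugation.

\subsection{Good Scales}
Let $Y$ be $X$ or $X/G$. We call a pair $(y,j)$, with $y\in Y$ and $j\ge0$ an integer, \emph{$\eps$-Euclidean of dimension $k$} if $\kappa^j\le\eps^2$ and the ball of radius $1/\eps$ about $y$ in $(Y,\kappa^{-j}d)$ is $\eps$-close, in the pointed Gromov--Hausdorff sense, to the ball of radius $1/\eps$ in $\R^k$. We allow $k=0$.

For $y\in X$ we call $(y,j)$ \emph{$\eps$-good of dimension $k$} if it is $\eps$-Euclidean of dimension $k$ in $X$ and its image in $X/G$ is $\eps$-Euclidean of some dimension. A pair which is not $\eps$-good of any dimension is \emph{$\eps$-bad}.

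\section{Proof of Theorem \ref{thm:cover}}

The proof rests on four lemmas. We state them, deduce the theorem, and then prove them in turn.

\begin{lemma}\label{lem:most}
For $\eps,\eta\in(0,1)$ there is $J_0(n,D,\eps,\eta)$ such that for all $J\ge J_0$,
\[
\int_X\#\{0\le j<J:\ (y,j)\text{ is $\eps$-bad}\}\,d\mu(y)\le\eta J\,.
\]
\end{lemma}

\begin{lemma}\label{lem:good}
Let $\eta>0$ and $\eps\le\eps(n,D,\eta)$. Let $(y,j)$ be $\eps$-good of dimension $k$, and let $K$ be a subgroup of $G$ contained in $S_y(\kappa^j)$. Then:
\begin{enumerate}
\item $\vol B(y,\kappa^{j+1})\ge\kappa^{k+\eta}\vol B(y,\kappa^j)$;
\item $K\subset S_y(\kappa^j/2)$;
\item $K$ is trivial if $k=n$, and $K$ has a cyclic subgroup of index at most $w(n)$ if $k=n-1$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:onescale}
Let $\eta>0$ and $\eps\le\eps(n,D,\eta)$. If $(y,j)$ is $\eps$-good and $p$ is defined with a radius $r\le\kappa^j$, then
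\[
\big\|p_{Q_{j+1}(y)}-p_{Q_j(y)}\big\|_{\ell^1(G)}\le\eta\,.
\]
\end{lemma}

A \emph{norm} on a finite group $G$ is a function $|\cdot|\ge0$ with $|1|=0$, $|a^{-1}|=|a|$ and $|ab|\le|a|+|b|$. An example is $|\cdot|_y$. We call $a$ \emph{$(t,\tau)$-short} if $|g^{-1}ag|\le t$ for at least $\tau|G|$ elements $g\in G$.

\begin{lemma}\label{lem:group}
There is $\beta=\beta(n)$ with the following property. Let $G$ be a finite group of length at most $n$ with a norm, and suppose that every nontrivial central subgroup contains an element of norm greater than $\rho$. If $0<\tau\le1/2$ and $t\le\tau^\beta\rho$, then the $(t,\tau)$-short elements lie in at most $\tau^{-\beta}$ cosets of $Z(G)$.
\end{lemma}

\subsection{Deduction of Theorem \ref{thm:cover}}

Fix $\delta\in(0,1)$. We choose, in this order, a small $\eta=\eta(n,D,\delta)\le\delta$, a number $\eps$ as in Lemmas \ref{lem:good} and \ref{lem:onescale}, and a large integer $J_*=J_*(n,D,\delta)\ge\max\{J_0,1/\eta\}$. Let $J$ be the least integer $J\ge J_*$ with $\kappa^J\le v^2$. Since $v\le C$,
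\begin{equation}\label{eq:J}
\kappa^{-J}\le C(n,D,\delta)\,v^{-2}\,.
\end{equation}
We write $P\lesssim P'$ if $P\le C\kappa^{-C\delta J}P'$ with $C=C(n,D)$. We will find an abelian subgroup $A\le G$ such that
\begin{equation}\label{eq:goal}
[G:Z(G)]\lesssim v^{-(n-1)}\,,\qquad [G:A]^2\lesssim v^{-(n-1)}\,.
\end{equation}
By \eqref{eq:J}, and since $\delta$ is arbitrary, this proves the theorem.

\medskip\noindent\textbf{Step 1: The entropy estimate.}
Let $1\le i\le3J$, and let $p^i$ be the function $p$ defined with $r=\kappa^i$. For probability measures on $G$ write $\KL(\sigma\|\sigma'):=\sum_a\sigma(a)\log(\sigma(a)/\sigma'(a))$. We have the chain rule
\begin{equation}\label{eq:chain}
\int_X\KL\big(p^i_{Q_i(y)}\big\|p^i_X\big)\,d\mu=\sum_{j=-1}^{i-1}\int_X\KL\big(p^i_{Q_{j+1}(y)}\big\|p^i_{Q_j(y)}\big)\,d\mu\,.
\end{equation}
Indeed, the $j$-th term is the mean Shannon entropy of $p^i_{Q_j(y)}$ minus that of $p^i_{Q_{j+1}(y)}$. So the sum telescopes, and the left side is the corresponding difference for $Q_{-1}$ and $Q_i$.

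By \eqref{eq:child}, $p^i_{Q_{j+1}(y)}\le C\,p^i_{Q_j(y)}$. If $\sigma\le C\sigma'$, then $\log x\le x-1$ gives $\KL(\sigma\|\sigma')\le C\|\sigma-\sigma'\|_{\ell^1}$. Hence each integrand on the right of \eqref{eq:chain} is at most $2C$, and by Lemma \ref{lem:onescale} it is at most $C\eta$ when $j\ge0$ and $(y,j)$ is $\eps$-good. By Lemma \ref{lem:most}, the left side of \eqref{eq:chain} is at most $C_1\eta J$ with $C_1=C_1(n,D)$.

Let $\ell:=\lceil\delta J\rceil$. There are at most $3/\delta$ multiples of $\ell$ in $[1,3J]$. By Markov's inequality we can fix a point $y\in X$ such that
\begin{itemize}
\item[(a)] $(y,j)$ is $\eps$-bad for at most $12\eta J$ values of $j<3J$;
\item[(b)] $\KL\big(p^i_{Q_i(y)}\big\|p^i_X\big)\le I:=6C_1\eta J/\delta$ for every multiple $i$ of $\ell$ in $[1,3J]$.
\end{itemize}
We give $G$ the norm $|\cdot|_y$, and set
\[
\cN(j):=1/\mu(B(y,\kappa^j))\,,\qquad T:=4(I+1)\,,\qquad\tau:=e^{-T}/4\,,\qquad C_2:=4+2A_0\,.
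\]
We take $\eta$ so small that $24\beta C_1\eta/\delta\le\frac\delta2\log(1/\kappa)$. Then for $J_*$ large,
\begin{equation}\label{eq:tau}
2C_2\,\tau^{-\beta}\le\kappa^{-\delta J}\,.
\end{equation}

\medskip\noindent\textbf{Step 2: Many short elements.}
Let $i$ be as in (b). We claim that at least $c\,|G|/\cN(i)$ elements of $G$ are $(C_2\kappa^i,\tau)$-short.

Put $\sigma:=p^i_{Q_i(y)}$ and $\bar\sigma:=p^i_X$. The measure $\sigma$ is supported in $S_y(C_2\kappa^i)$. By \eqref{eq:count} and \eqref{eq:f}, $\sigma(a)\le C\,\cN(i)/|G|$ for all $a$.

Since $\sigma\log(\bar\sigma/\sigma)\le\bar\sigma$, the positive part of $\log(\sigma/\bar\sigma)$ has $\sigma$-integral at most $I+1$. Thus $E:=\{\sigma>e^T\bar\sigma\}$ satisfies $\sigma(E)\le1/4$. Let $E'$ be the set of elements of $S_y(C_2\kappa^i)$ which are not $(C_2\kappa^i,\tau)$-short. It meets each conjugacy class in a proportion less than $\tau$. As $\bar\sigma$ is invariant under conjugation, $\bar\sigma(E')\le\tau$, and hence $\sigma(E'\setminus E)\le e^T\tau=1/4$. So the short elements have $\sigma$-measure at least $1/2$, and the claim follows.

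\medskip\noindent\textbf{Step 3: Centers of quotients.}
Let $j<J$ and suppose that $(y,j)$ is $\eps$-good. Let $K_j$ be maximal among the normal subgroups of $G$ contained in $S_y(\kappa^j)$, and let $H_j\le G$ be the preimage of $Z(G/K_j)$. We claim that
\begin{equation}\label{eq:Hj}
[G:H_j]\lesssim\cN(j)\,.
\end{equation}
Give $G/K_j$ the quotient norm, which is the minimum of $|\cdot|_y$ on a coset. Suppose that all elements of a central subgroup of $G/K_j$ have norm at most $\rho:=\kappa^j/2$. By Lemma \ref{lem:good} (2) its preimage lies in $S_y(\kappa^j)$, so it is trivial by maximality.

Let $i$ be the least multiple of $\ell$ with $i\ge j+\ell$. Then $i\le j+2\ell\le3J$, and $C_2\kappa^i\le\tau^\beta\rho$ by \eqref{eq:tau}. Short elements of $G$ project to short elements of $G/K_j$. By Lemma \ref{lem:group}, the elements found in Step 2 lie in at most $\tau^{-\beta}$ cosets of $H_j$. Thus $[G:H_j]\le C\tau^{-\beta}\cN(i)$. By doubling $\cN(i)\lesssim\cN(j)$, and \eqref{eq:Hj} follows from \eqref{eq:tau}.

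\medskip\noindent\textbf{Step 4: Two scales.}
We have $\cN(0)\le C$, and $\cN(j+1)\le C\,\cN(j)$ for every $j$. If $(y,j)$ is $\eps$-good of dimension $k$, then $\cN(j+1)\le\kappa^{-k-\eta}\cN(j)$ by Lemma \ref{lem:good} (1). On the other hand, by Bishop's inequality,
\begin{equation}\label{eq:Bishop}
\cN(j)\ge c\,v\,\kappa^{-nj}\,.
\end{equation}

There is $j<J$ such that $(y,j)$ is $\eps$-good of dimension $n$. Otherwise (a) would give $\cN(J)\le C\kappa^{-(n-1+C\eta)J}$, and \eqref{eq:Bishop} would give $v\le C\kappa^{(1-C\eta)J}$. This contradicts $v\ge\kappa^{J/2}$ for $\eta$ small and $J_*$ large.

Let $j_1$ be the least such $j$. Let $j_2\le j_1$ be the least $j$ such that $(y,j)$ is $\eps$-good of dimension at least $n-1$. Using (a) and $\eta\le\delta$ we get
\[
\cN(j_2)\lesssim\kappa^{-(n-2)j_2}\,,\qquad\cN(j_1)\lesssim\kappa^{-(n-2)j_2-(n-1)(j_1-j_2)}=\kappa^{-(n-1)j_1+j_2}\,.
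\]
Comparing the second estimate with \eqref{eq:Bishop} gives $v\lesssim\kappa^{j_1+j_2}$.

By Lemma \ref{lem:good} (3), $K_{j_1}$ is trivial, so $H_{j_1}=Z:=Z(G)$. Put $H:=H_{j_2}$. By \eqref{eq:Hj},
\begin{equation}\label{eq:product}
[G:H]\,[G:Z]\lesssim\cN(j_2)\,\cN(j_1)\lesssim\kappa^{-(n-1)(j_1+j_2)}\lesssim v^{-(n-1)}\,.
\end{equation}
In particular the first estimate in \eqref{eq:goal} holds.

\medskip\noindent\textbf{Step 5: The abelian subgroup.}
Put $K:=K_{j_2}$. Then $Z\le H$ and $[H,H]\le K$, and $K$ has a cyclic subgroup of index at most $w$ by Lemma \ref{lem:good} (3). Let $A$ be a maximal abelian normal subgroup of $H$. It contains $Z$, and it is its own centralizer in $H$ because $H$ is nilpotent.

Each $h\in H$ defines a homomorphism $A/Z\to A\cap K$ by $a\mapsto a^{-1}hah^{-1}$. Two elements of $H$ define the same homomorphism only if they lie in the same coset of $A$. The group $A/Z$ has at most $[A:Z]$ homomorphisms to any cyclic group, and at most $w^n$ to any group of order at most $w$. Hence
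\[
[H:A]\le|\Hom(A/Z,A\cap K)|\le w^n[A:Z]\,.
\]
Therefore $[H:A]^2\le w^n[H:Z]$, and so $[G:A]^2\le w^n[G:H][G:Z]$. Together with \eqref{eq:product} this proves \eqref{eq:goal}. \qed

\subsection{Proof of Lemma \ref{lem:most}}

The projection $X\to X/G$ pushes $\mu$ to the normalized volume of $X/G$. So it is enough to prove the analogous estimate for pairs which are not $\eps$-Euclidean, in any closed $Y^n$ with $\Ric\ge-(n-1)$ and $\diam\le D$. Let $e(y,j):=0$ if $(y,j)$ is $\eps$-Euclidean of some dimension, and $e(y,j):=1$ otherwise.

\medskip\noindent\textbf{Claim:} For $\eta'>0$ there is $L_0(n,D,\eps,\eta')$ such that for every $Y$, $x\in Y$ and $j\ge0$ there is $1\le L\le L_0$ for which the average of $\sum_{i<L}e(\cdot,j+i)$ over $B(x,2A_0\kappa^j)$ is at most $\eta'L$.
\medskip

Suppose that the estimate fails for $(Y_\alpha,x_\alpha,j_\alpha)$ and all $L\le\alpha$. Rescale distances by $\kappa^{-j_\alpha}$, normalize the volume so that $B(x_\alpha,2A_0)$ has measure one, and pass to a limit $(Y_\infty,x_\infty,\nu)$.

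By (R1) there are an integer $i_0$ with $\kappa^{i_0}\le\eps^2$ and a compact set $F\subset\bar B(x_\infty,2A_0)$ with $\nu(\bar B(x_\infty,2A_0)\setminus F)\le\eta'/4$ which have the following property. For $z\in F$ and $i\ge i_0$, the ball of radius $2/\eps$ about $z$ in $(Y_\infty,\kappa^{-i}d)$ is $\eps/100$-close to a Euclidean ball.

Fix $L\ge4i_0/\eta'$. For large $\alpha$, every $y\in Y_\alpha$ in a fixed small neighborhood of $F$ has $e(y,j_\alpha+i)=0$ for $i_0\le i<L$. So the upper limit of the averages is at most $i_0+\eta'L/4\le\eta'L/2$. This contradiction proves the claim.

\medskip
Let $Q\in\cQ_j$ with $j\le J$. We show by downward induction on $j$ that the average of $\sum_{j\le i<J}e(\cdot,i)$ over $Q$ is at most $C\eta'(J-j)+L_0$. Take $L$ from the claim, with $x\in Q$. If $j+L>J$, the sum is at most $L_0$. Otherwise the first $L$ terms have average at most $C\eta'L$ over $Q$, by doubling, and we apply the induction hypothesis to the cubes of $\cQ_{j+L}$ inside $Q$. The case $j=0$, with $\eta'$ small and $J$ large, gives the lemma. \qed

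\subsection{Proof of Lemma \ref{lem:good}}\label{sec:good}

Consider a sequence $(X_\alpha,G_\alpha,y_\alpha,j_\alpha)$ such that $(y_\alpha,j_\alpha)$ is $\eps_\alpha$-good of dimension $k$ and $\eps_\alpha\to0$. Rescale distances by $\kappa^{-j_\alpha}$, so that $\Ric\ge-o(1)$. Along a subsequence, $(X_\alpha,y_\alpha,G_\alpha)$ converges to $(\R^k,0,G_\infty)$. The group $G_\infty$ is nilpotent of class at most $n$, and $\R^k/G_\infty$ is isometric to some $\R^{k'}$.

\medskip\noindent\textbf{Claim:} $G_\infty$ consists of translations.
\medskip

Let $\pi:\R^k\to\R^{k'}$ be the quotient map, with $\pi(0)=0$. The $l$-th coordinate axis lifts to a line $t\mapsto te$. The function $\pi_l$ is $1$-Lipschitz and $\pi_l(te)=t$, so letting $t\to\pm\infty$ in $|\pi_l(x)-t|\le|x-te|$ gives $\pi_l(x)=\langle x,e\rangle$. Thus $\pi$ is linear. The group $G_\infty$ acts transitively on $V:=\ker\pi$, and its linear parts fix $V^\perp$ pointwise.

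It remains to see that a transitive nilpotent group of isometries of a Euclidean space $V$ consists of translations. We use induction on $\dim V$. A nontrivial central element has constant displacement, so it is the translation by a vector $u\neq0$. All linear parts fix $u$. By induction, applied to $V/\R u$, they also fix $u^\perp$ pointwise. This proves the claim.

\medskip
It now suffices to verify the three assertions of the lemma for large $\alpha$ along such a sequence. Assertion (1) follows from (R2).

Let $K_\alpha\subset S_{y_\alpha}(1)$ be subgroups. A limit of elements of $K_\alpha$ is a translation all of whose powers move $0$ by at most $1$, so it is the identity. Thus the displacement of the elements of $K_\alpha$ tends to zero uniformly on bounded sets. This gives (2), and shows that $X_\alpha/K_\alpha\to\R^k$.

Let $k=n$. The preimage of the unit ball about the image of $y_\alpha$ in $X_\alpha/K_\alpha$ lies in $B(y_\alpha,1+o(1))$, and has $|K_\alpha|$ times the volume of that unit ball. By (R2) for $X_\alpha$ and for $X_\alpha/K_\alpha$, we get $|K_\alpha|\le1+o(1)$.

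Let $k=n-1$. Every element of $K_\alpha$ is represented by a loop of length $o(1)$ in $X_\alpha/K_\alpha$. So $K_\alpha$ is a quotient of the group $\Pi$ of Theorem \ref{thm:Margulis} (2). This proves (3). \qed

\subsection{Proof of Lemma \ref{lem:onescale}}

We first show that $p$ is almost constant along an invariant, almost parallel vector field. The constant below does not depend on $r$.

\medskip\noindent\textbf{Claim:} If $W$ is a smooth $G$-invariant vector field on $X$, then for every ball $B(x,s)$,
\begin{equation}\label{eq:transport}
\int_{B(x,s)}\sum_{a\in G}|\langle W,\nabla p_a\rangle|\le C\int_{B(x,s+6r)}|\nabla W|\,.
\end{equation}
\medskip

The flow $\Phi_t$ of $W$ commutes with $G$. Changing variables,
\[
f_a(\Phi_ty)=\int_X\omega(\Phi_ty,\Phi_tz)\,\omega(\Phi_tz,\Phi_t(ay))\,\mathrm{Jac}\,\Phi_t(z)\,dz\,.
\]
Put $h(y,z):=r^{-1}\int_{\gamma_{yz}}|\nabla W|$ if $d(y,z)\le2r$, and $h(y,z):=0$ otherwise. This function is defined for $z$ outside the cut locus of $y$, and it is symmetric and $G$-invariant. By the first variation formula, the derivative of $\omega(\Phi_ty,\Phi_tz)$ at $t=0$ is bounded by $2h(y,z)$. Differentiating under the integral sign, we bound $|\langle W,\nabla f_a\rangle|(y)$ by
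\[
C\int_X\Big(h(y,z)\,\omega(z,ay)+\omega(y,z)\,h(z,ay)+|\nabla W|(z)\,\omega(y,z)\,\omega(z,ay)\Big)dz\,.
\]
In the middle term substitute $az$ for $z$, which turns it into $\omega(y,az)\,h(z,y)$. Every term now vanishes unless $d(y,z)\le2r$ and $a\in S_y(4r)$. Also $\sum_a|\langle W,\nabla p_a\rangle|\le 2f^{-1}\sum_a|\langle W,\nabla f_a\rangle|$. Summing over $a$ and using \eqref{eq:count} and \eqref{eq:f}, we obtain
\[
\sum_a|\langle W,\nabla p_a\rangle|(y)\le\frac{C}{\vol B(y,r)}\int_{B(y,2r)}\big(h(y,z)+|\nabla W|(z)\big)\,dz\,.
\]
By (R4) and doubling, the integral of the right side over a ball $B(x',r)$ is at most $C\int_{B(x',6r)}|\nabla W|$. Summing over a maximal $r$-separated set of points $x'\in B(x,s)$ proves the claim.

\medskip
Now suppose that the lemma fails for some $\eta$ along a sequence with $\eps_\alpha\to0$. Rescale and pass to a limit as in Section \ref{sec:good}, and normalize the volume so that $B(y_\alpha,1)$ has measure one. Then $r_\alpha\le1$, and \eqref{eq:transport} is unaffected. Let $Q_\alpha'\subset Q_\alpha$ be the two cubes. If $k=0$, both equal $X_\alpha$ for large $\alpha$, a contradiction. So let $k\ge1$.

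\medskip\noindent\textbf{Step 1: Test functions.}
By \eqref{eq:boundary}, for a fixed small $t$ the function $\min\{1,d(\cdot,X_\alpha\setminus Q_\alpha)/t\}$, normalized to have integral one, is $\eta/8$-close in $L^1$ to the normalized indicator function of $Q_\alpha$. Call it $\varphi_\alpha$, and define $\varphi'_\alpha$ from $Q'_\alpha$ in the same way. Since $\sum_ap_a=1$, the failure of the lemma gives
\begin{equation}\label{eq:contra}
\sum_a\Big|\int(\varphi_\alpha-\varphi'_\alpha)\,p_a\Big|\ge\frac{3\eta}{4}\,.
\end{equation}
The functions $\varphi_\alpha$ and $\varphi_\alpha'$ are uniformly Lipschitz, with uniformly bounded supports. Along a subsequence they converge to compactly supported functions $\varphi$ and $\varphi'$ on $\R^k$. By (R2), $\varphi-\varphi'$ has Lebesgue integral zero. After mollification it is the divergence of a compactly supported vector field. So there is a smooth vector field $u$, supported in some ball $B(0,R)$, such that
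\[
\|\varphi-\varphi'-\dv u\|_{L^1}\le\eta/4
\]
with respect to the limit measure. From here on constants may depend on $R$ and $u$, but not on $\alpha$.

\medskip\noindent\textbf{Step 2: Invariant vector fields.}
Let $R':=R+7$, and let $b:B(y_\alpha,10R')\to\R^k$ be as in (R3). For $g\in\Sigma:=S_{y_\alpha}(2R'+2)$ the map $b\circ g-b$ is harmonic on $B(y_\alpha,5R')$. Its oscillation there tends to zero, uniformly in $g\in\Sigma$, because $G_\infty$ consists of translations. By the Cheng--Yau gradient estimate,
\begin{equation}\label{eq:CY}
\max_{g\in\Sigma}\ \sup_{B(y_\alpha,R')}|\nabla(b\circ g)-\nabla b|\to0\,.
\end{equation}

Take a smooth function $0\le\zeta\le1$ which equals $1$ on $B(y_\alpha,R'+1)$, is supported in $B(y_\alpha,R'+2)$, and has $|\nabla\zeta|\le2$. On the $G_\alpha$-invariant open set where the denominator is positive, define
\[
\zeta_g:=\frac{\zeta\circ g}{\sum_{g'\in G_\alpha}\zeta\circ g'}\,,\qquad W_l:=\sum_{g\in G_\alpha}\zeta_g\,\nabla(b_l\circ g)\,,\qquad l=1,\dots,k\,.
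\]
The fields $W_l$ are $G_\alpha$-invariant. Multiplying by an invariant cutoff function, we extend them to $X_\alpha$ without changing them on $B(y_\alpha,R')$.

On $B(y_\alpha,R')$ only elements $g\in\Sigma$ contribute. The denominator at a point $z$ of this ball is at least $|S_z(1)|$, which is at least $c|\Sigma|$ by \eqref{eq:count}. Hence on this ball
\[
\zeta_g+|\nabla\zeta_g|\le C/|\Sigma|\,,\qquad\sum_{g\in\Sigma}\zeta_g=1\,.
\]
By \eqref{eq:CY}, $W_l-\nabla b_l\to0$ uniformly on $B(y_\alpha,R')$. Moreover,
\[
\nabla W_l=\sum_{g\in\Sigma}\nabla\zeta_g\otimes\big(\nabla(b_l\circ g)-\nabla b_l\big)+\sum_{g\in\Sigma}\zeta_g\Hess(b_l\circ g)\,.
\]
The first sum tends to zero uniformly. The integral of the norm of the second sum over $B(y_\alpha,R')$ is at most $C\int_{B(y_\alpha,R'+2)}|\Hess b_l|$. By (R3) we conclude that
\begin{equation}\label{eq:parallel}
\int_{B(y_\alpha,R')}|\nabla W_l|\to0\,.
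\end{equation}

\medskip\noindent\textbf{Step 3: Integration by parts.}
The vector field $U:=\sum_l(u_l\circ b)\,W_l$ is supported in $B(y_\alpha,R+1)$ for large $\alpha$, and we extend it by zero outside the domain of $b$. We have
\[
\dv U=\sum_{l,l'}(\partial_{l'}u_l\circ b)\,\langle\nabla b_{l'},W_l\rangle+\sum_l(u_l\circ b)\dv W_l\,.
\]
By (R3) and Step 2, $\dv U-(\dv u)\circ b\to0$ in $L^1$. Thus $\|\varphi_\alpha-\varphi'_\alpha-\dv U\|_{L^1}\le\eta/4+o(1)$. On the other hand, by \eqref{eq:transport} and \eqref{eq:parallel},
\[
\sum_a\Big|\int p_a\dv U\Big|\le C\sum_l\int_{B(y_\alpha,R+1)}\sum_a|\langle W_l,\nabla p_a\rangle|\to0\,.
\]
Since $\sum_ap_a=1$, the left side of \eqref{eq:contra} is at most $\eta/4+o(1)$. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:group}}

Let $Z_0=\{1\}$, $Z_1=Z(G)$, \dots, $Z_n=G$ be the upper central series. Put $\beta_2:=6$ and $\beta_j:=7\beta_{j-1}+3$.

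\medskip\noindent\textbf{Claim:} Let $j\ge2$, $0<\tau\le1/2$ and $t\le\tau^{\beta_j}\rho$. Then every $(t,\tau)$-short element $a\in Z_j$ has order at most $\tau^{-\beta_j}$ in $G/Z_1$.
\medskip

The case $j=n$ and \eqref{eq:order} prove the lemma, with $\beta:=(n^2+1)\beta_n$.

To prove the claim, put $c_b:=a^{-1}bab^{-1}$ for $b\in G$. Then $b\mapsto c_b$ induces a homomorphism $G\to Z_{j-1}/Z_{j-2}$, and for every integer $e$,
\begin{equation}\label{eq:power}
ba^eb^{-1}\equiv a^ec_b^{\,e}\pmod{Z_{j-2}}\,.
\end{equation}
The set $F:=\{g:|g^{-1}ag|\le t\}$ has density at least $\tau$ in $G$, and the corresponding set for $bab^{-1}$ is $bF$. So $|g^{-1}c_bg|\le2t$ for $g\in F\cap bF$. Averaged over $b$, the density of $F\cap bF$ is at least $\tau^2$. Hence it is at least $\tau^2/2$ for a proportion at least $\tau^2/2$ of the elements $b$. Since $\tau^2/2\ge\tau^3$,
\begin{equation}\label{eq:comm}
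c_b\text{ is $(2t,\tau^3)$-short for at least $\tau^3|G|$ elements $b$.}
\end{equation}

Let $j=2$. The elements $c_b$ form a central subgroup $P$, and each value is taken equally often. By \eqref{eq:comm}, the symmetric set $S:=\{z\in P:|z|\le2t\}$ has at least $\tau^3|P|$ elements. Every element of $\langle S\rangle$ is a product of at most $3\tau^{-3}$ elements of $S$, because the translates of $S$ by every third vertex of a geodesic in the Cayley graph are disjoint. So the norm is at most $6\tau^{-3}t\le\rho$ on $\langle S\rangle$, and $\langle S\rangle$ is trivial by hypothesis. Thus $|P|\le\tau^{-3}$, and $a^{|P|}$ is central by \eqref{eq:power}.

Let $j\ge3$ and write $\beta':=\beta_{j-1}$. Since $2t\le\tau^{3\beta'}\rho$, the induction hypothesis shows that each $c_b$ in \eqref{eq:comm} has order at most $\tau^{-3\beta'}$ in $G/Z_1$. So there is a positive integer $e\le\tau^{-3\beta'}$ such that $c_b^{\,e}\in Z_1\subset Z_{j-2}$ for at least $\tau^{3+3\beta'}|G|$ elements $b$. The homomorphism $G\to Z_{j-1}/Z_{j-2}$ given by $b\mapsto c_b^{\,e}$ therefore has an image of order $e'\le\tau^{-3-3\beta'}$. By \eqref{eq:power}, $a^{ee'}\in Z_{j-1}$.

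The element $a^{ee'}$ is $(ee't,\tau)$-short, and $ee't\le\tau^{-3-6\beta'}t\le\tau^{\beta'}\rho$. By induction it has order at most $\tau^{-\beta'}$ in $G/Z_1$. So $a$ has order at most $\tau^{-3-7\beta'}$ in $G/Z_1$, as claimed. \qed

\section{Proof of Theorem \ref{thm:main}}

Write the universal cover as $\R^m\times N$, and scale so that $\diam N=1$ unless $N$ is a point. The group $\Gamma:=\pi_1(M)$ acts by product isometries. By \cite{CG} it has a normal subgroup $\Lambda\cong\Z^m$ of finite index which acts on $\R^m$ as a lattice of translations. The subgroups $\Lambda_i:=i!\,\Lambda$ are normal in $\Gamma$. They decrease and have trivial intersection.

The linear parts of the action of $\Gamma$ on $\R^m$ form a finite group of automorphisms of the lattice $\Lambda_i$. Up to conjugacy, $\mathrm{GL}_m(\Z)$ has finitely many finite subgroups. So for each $i$ we can choose a $\Gamma$-invariant Euclidean metric on $\R^m$ for which the torus $\R^m/\Lambda_i$ has diameter at most $1$ and volume at least $c(n)$. With the resulting product metric, $X_i:=(\R^m\times N)/\Lambda_i$ satisfies
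\[
\Ric\ge0\,,\qquad\diam X_i\le2\,,\qquad\vol X_i\ge c(n)\,v(M)\,.
\]
The finite group $\Gamma/\Lambda_i$ acts freely and isometrically on $X_i$.

Apply Theorem \ref{thm:cover} and take preimages in $\Gamma$. We obtain subgroups $A_i,Z_i\le G_i\le\Gamma$ such that $A_i/\Lambda_i$ is abelian, $Z_i/\Lambda_i$ is central in $G_i/\Lambda_i$, and
\begin{gather*}
[\Gamma:G_i]\le C(n)\,,\qquad[G_i:A_i]\le C(n,\delta)\,v(M)^{-\frac{n-1}{2}-\delta}\,,\\
[G_i:Z_i]\le C(n,\delta)\,v(M)^{-(n-1)-\delta}\,.
\end{gather*}
These bounds do not depend on $i$, and the finitely generated group $\Gamma$ has finitely many subgroups of each finite index. So one triple $(A,Z,G)$ occurs for infinitely many $i$. The commutator subgroups $[A,A]$ and $[Z,G]$ then lie in every $\Lambda_i$, and so are trivial. Thus $A$ is abelian and $Z\le Z(G)$. \qed

\end{document}
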